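# Coulomb friction from frictionless contact of rough viscoelastic solids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Amontons–Coulomb law of dry friction from non-interpenetration of matter. A non-linear viscoelastic solid with inertia, strain-gradient viscosity and a rough surface moves over a rigid rough floor, and the contact is frictionless. We give explicit roughness profiles for which, as their size tends to zero, every limit of weak solutions satisfies the Signorini condition together with the exact pointwise Coulomb law. The result holds in two and three dimensions and covers impact, stick, slip and separation. The friction coefficient is a slope of the roughness and is independent of load, speed and viscosity.

## 1. Introduction

The oldest explanation of dry friction is geometric. Euler [8] pictured the ground as a row of teeth of slope $\mu$, so that a sliding body is always being pushed uphill. The oldest objection is due to Leslie [11]: what climbs one side of a tooth descends the other, and the two contributions should cancel. In the physics of rubber friction it is accepted that viscosity in the bulk breaks this symmetry [13, 15]. The mathematical theory of contact, however, takes the friction law as a postulate [7].

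Češík, Gravina and Kampschulte [5, 6] showed that collisions of viscoelastic solids can be described with non-interpenetration as the only contact law. The resulting force is normal to the surfaces. Among the problems left open in [5] is the limit in which surface irregularities become infinitely fine, and its relation to friction. We show that this limit can produce Coulomb's law exactly.

Consider a deformation $\eta$ of a body $Q\subset\mathbb R^n$ that obeys
$$\partial_{tt}\eta+DE(\eta)+D_2R(\eta,\partial_t\eta)=f+\sigma,$$
where $E$ is the elastic energy, $R$ the dissipation potential and $\sigma=(\sigma',\sigma_n)$ the contact force. Over the flat floor $\{y_n=0\}$, the Signorini–Coulomb conditions read
$$\eta_n\ge0,\quad \sigma_n\ge0,\quad \eta_n\sigma_n=0,\qquad |\sigma'|\le\mu\sigma_n,\quad \sigma'\cdot\partial_t\eta'=-\mu\sigma_n|\partial_t\eta'|.\tag{1.1}$$

**Theorem** (Theorem 2.5, abridged). *Let $n\in\{2,3\}$ and $\mu>0$, and assume that the available energy cannot shear the surface of $Q$ beyond a threshold depending on $\mu$. There are explicit rough bodies converging to $Q$, and explicit rough floors converging to the plane, with the following property. The frictionless problems have weak solutions on $[0,T]$, and every sequence of such solutions has a subsequence that converges to a solution of (1.1).*

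For $n=2$ and $\mu<1$ the floor is Euler's sawtooth. For $n=3$ and $\mu<1$ it is an isotropic superposition of sawteeth on separated scales, in the spirit of Archard's multiscale surfaces [2]. For $\mu\ge1$ we add terraces along its level lines.

The closest rigorous results are those of Mielke [12] and of Gidoni and DeSimone [9], who obtain rate-independent friction from overdamped springs or bristles in a wiggly landscape. There the friction threshold is fixed by the model, whereas in (1.1) it is proportional to an unknown contact pressure. Ballard and Iurlano [3] homogenize a Coulomb law that is already imposed on the small scale. For viscous fluids, roughness is known to turn perfect slip into adherence [4]. The proportionality between friction and surface slope for Kelvin bodies appears heuristically in [15]. To our knowledge, (1.1) has not previously been derived from a frictionless continuum model.

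The mechanism is as follows. Inertia confines the response to a short impulse to a small region around the asperity that receives it. That response is described by the diagonal of a heat kernel, which is positive and does not oscillate. An asperity that has been pushed up therefore cannot come down fast enough to press on the descending side of a tooth. We prove that this selection takes place at every scale of the floor, and that the selected slopes add up to $\mu$ times the sliding direction.

Two restrictions should be stated at the outset. The material is of third grade in both elasticity and viscosity, so that a single asperity can carry a force. Such higher-order viscosities appear as regularizations in [1] and [5, Section 4]; the one used here is frame indifferent and stays fixed. Moreover, we treat contact with the floor only and do not impose self-contact.

### 1.1. Structure of the paper

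Section 2 contains the model and the main results. Section 3 treats compactness, existence and the velocity on the contact set. In Section 4 we derive Coulomb's law at one asperity. In Section 5 we let the number of asperities tend to infinity. Section 6 discusses the hypotheses.

### 1.2. Notation

Throughout, $n\in\{2,3\}$, $\alpha=n/6$, and $y=(y',y_n)$ for $y\in\mathbb R^n$. We write $H=L^2(Q;\mathbb R^n)$ and $V=W^{3,2}(Q;\mathbb R^n)\subset C^{1,1/2}$, and $n_Q$ is the interior normal. For $r\neq0$,
$$\Delta_ru(t)=\frac{u(t+r)-u(t)}r,\qquad M_ru(t)=\frac1r\int_t^{t+r}u(s)\,ds,$$
so that $\Delta_r=M_r\partial_t$. The constants $c,C>0$ never depend on the roughness scales $\varepsilon,\delta$.

## 2. Modelling of rough viscoelastic solids and statement of the main results

### 2.1. Viscoelastic solids

Let $Q$ be a bounded Lipschitz domain with unit mass density. For constants $c_0,c_1,c_2>0$ we set
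$$E(\eta)=\int_QW(\nabla\eta)+\frac{c_0}2|\nabla^3\eta|^2\,dx,$$
$$R(\eta,u)=\frac12\int_Qc_1|\nabla\eta^T\nabla u+\nabla u^T\nabla\eta|^2+c_2\big|\nabla^3u-\nabla u(\nabla\eta)^{-1}\nabla^3\eta\big|^2\,dx.$$
For $u=\partial_t\eta$, the expression inside the last square equals $\nabla\eta\,\partial_t[(\nabla\eta)^{-1}\nabla^3\eta]$. Hence $R$ is frame indifferent. We assume:

- **(W.1)** $W\ge0$ is of class $C^2$ on an open set $\mathcal O\subset\{\det F>0\}$, and $W=\infty$ elsewhere.
- **(W.2)** $W(F)\ge c|F|^2-1/c$.
- **(W.3)** On each bounded subset of $\mathcal O$ we have $W(F)\ge c\operatorname{dist}(F,\partial\mathcal O)^{-2n}-1/c$ for some $c>0$.

On a sublevel set of $E$, the gradient $\nabla\eta$ is bounded in $W^{2,2}\subset C^{0,1/2}$. Since $|x|^{-n}$ is not integrable, (W.3) confines its values to a compact subset of $\mathcal O$. This is the argument of Healey and Krömer [10].

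We fix $\mu,T>0$, an initial deformation $\eta_0\in V$ with $E(\eta_0)<\infty$ and $(\eta_0)_n\ge0$, an initial velocity $\eta^*\in H$, and $f\in L^2(0,T;H)$.

**Definition 2.1.** A *motion* of $Q$ consists of $\eta\in W^{1,2}(0,T;V)\cap W^{1,\infty}(0,T;H)$ with $\eta(0)=\eta_0$, and a measure $\sigma=(-q,1)\sigma_n$ on $[0,T)\times\partial Q$ with $\sigma_n\ge0$ and $|q|\le2\mu$. We require
$$\int_0^TDE(\eta)\langle\varphi\rangle+D_2R(\eta,\partial_t\eta)\langle\varphi\rangle-\langle\partial_t\eta,\partial_t\varphi\rangle-\langle f,\varphi\rangle\,dt-\langle\eta^*,\varphi(0)\rangle=\int\varphi\cdot d\sigma\tag{2.1}$$
for all $\varphi\in W^{1,2}(0,T;V)$ that vanish near $T$. We also require, for almost all $t$,
$$E(\eta(t))+\tfrac12\|\partial_t\eta(t)\|_H^2+\int_0^t2R(\eta,\partial_t\eta)\,ds\le E(\eta_0)+\tfrac12\|\eta^*\|_H^2+\int_0^t\langle f,\partial_t\eta\rangle\,ds.\tag{2.2}$$

By (2.2), every motion satisfies
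$$E(\eta(t))\le E_0:=2E(\eta_0)+\|\eta^*\|_H^2+\|f\|^2_{L^1(0,T;H)}.$$
We show in Section 3 that $\sigma$ does not charge $\{t=0\}$, and that $\Delta_r\eta$ converges in $L^1_{loc}(\sigma_n)$ for $0<t<T$ as $r\to0$. This limit is what $\partial_t\eta$ means on the contact set.

For a continuous, piecewise affine $h\colon\mathbb R^{n-1}\to(-\infty,0]$, let $\partial h(x)$ be the convex hull of the gradients of the pieces that meet at $x$.

**Definition 2.2.** A motion is a *frictionless solution over $h$* if $\eta_n\ge h(\eta')$ everywhere and
$$\eta_n=h(\eta'),\qquad q\in\partial h(\eta')\qquad\sigma_n\text{-a.e.}$$

On a facet of the floor this says that the force is normal to the facet. At a crease any convex combination of the adjacent normals is allowed (compare [6]).

**Definition 2.3.** A motion is a *Coulomb solution* if $\eta_n\ge0$ everywhere and, $\sigma_n$-a.e., we have $\eta_n=0$, $|q|\le\mu$ and
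$$q\cdot\partial_t\eta'=\mu|\partial_t\eta'|.\tag{2.3}$$

### 2.2. Rough floors and rough bodies

Let $Z_\epsilon(r)=-\operatorname{dist}(r,\epsilon\mathbb Z)$ be the sawtooth of period $\epsilon$. Fix an integer $N>\mu^2$ and put $\theta=\mu/N$, so that $\theta\mu<1$. Let $K=K(\varepsilon)$ be integers with $K\to\infty$ as $\varepsilon\to0$. We set

- $J=1$, $m=1$ and $\ell_1=1$ if $n=2$;
- $J=K^2$, $m=\pi/(2K^2)$ and $\ell_j=(\cos\frac{\pi j}K,\sin\frac{\pi j}K)$ if $n=3$.

With $L=J+N-1$, choose scales such that
$$\varepsilon_0=\exp(-\exp K^5),\qquad\varepsilon_1=\varepsilon,\qquad\varepsilon_{j+1}\le\varepsilon_j^{\exp(K^5)}\quad(0\le j\le L).\tag{2.4}$$
This is possible whenever $K(\varepsilon)$ grows slowly enough. The floor is the graph of
$$h_\varepsilon=\theta\Big(g+\sum_{j=J+1}^LZ_{\varepsilon_j}\circ g\Big),\qquad g(x)=m\sum_{j=1}^JZ_{\varepsilon_j}(\ell_j\cdot x).\tag{2.5}$$
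If $\mu<1$ we may take $N=1$, and then $h_\varepsilon=\mu g$. For $n=2$ this is the single sawtooth $\mu Z_\varepsilon$. For $n=3$, comparison with an integral gives
$$\frac\pi{2K}\sum_{j=iK+1}^{iK+K}|\ell_j\cdot w|=(1+O(1/K))|w|.\tag{2.6}$$
In all cases $-C\varepsilon\le h_\varepsilon\le0$ and $\operatorname{Lip}h_\varepsilon\le\min\{2\mu,\mu+O(1/K)\}$.

If $Q$ is smooth, we roughen it by carving out conical asperities of steepness $\Lambda$. Let $S_\delta\subset\partial Q$ be finite and $\delta$-dense, and put
$$Q_\delta=Q\setminus\{p+sn_Q(p):p\in\partial Q,\ 0\le s\le\Lambda\operatorname{dist}(p,S_\delta)\}.$$
For fixed $\Lambda$ and small $\delta$ these domains are uniformly Lipschitz. Motions of $Q_\delta$ are defined with the restrictions of the data.

A point $a\in\partial Q$ of a Lipschitz body is a *tip* of a deformation $\eta$ if, for some $c>0$,
$$\eta_n(x)-\eta_n(a)\ge\mu|\eta'(x)-\eta'(a)|+c|x-a|\quad\text{for all }x\in\overline Q\text{ near }a.\tag{2.7}$$
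Thus a tip is a corner that points downwards and is sharper than the floor.

### 2.3. Statement of the main results

We say that motions $(\eta_l,\sigma_l)$ of $Q_l\subset Q$ *converge* to $(\eta,\sigma)$ if $\sup_t\|\eta_l(t)-\eta(t)\|_{W^{3,2}(Q_l)}\to0$ and $\sigma_l\overset*\rightharpoonup\sigma$ on $[0,T)\times\overline Q$.

**Theorem 2.4** (Friction at a tip). *Let $Q$ be a bounded Lipschitz domain. Frictionless solutions over $h_\varepsilon$ exist. As $\varepsilon\to0$, every sequence of them has a subsequence converging to a motion with $\eta_n\ge0$, for which $\eta_n=0$ and $|q|\le\mu$ hold $\sigma_n$-a.e. If $0<t_0<T$ and $a$ is a tip of $\eta(t_0)$, then (2.3) holds $\sigma_n$-a.e. near $(t_0,a)$.*

For a smooth body we must ensure that the asperities are not sheared so far that their flanks reach the floor. Using operator norms, let
$$\gamma=\sup\big\{|\nabla\eta(x)|\,|\nabla\eta(x)^{-1}|:x\in\partial Q,\ E(\eta)\le E_0\big\}<\infty.$$
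Our hypothesis is
$$\mu^2(\gamma^2-1)<1.\tag{H}$$
It holds for arbitrary data if $\mu$ is small, and for arbitrary $\mu$ if the body is stiff (Section 6.1).

**Theorem 2.5** (Derivation of Coulomb's law). *Let $Q$ be smooth, assume (H), and let $\Lambda\ge\Lambda_0(\mu,\gamma)$. There is a function $\bar\varepsilon(\delta)>0$ with the following property. Let $\delta_l\to0$ and $\varepsilon^{(l)}\le\bar\varepsilon(\delta_l)$, and let $(\eta_l,\sigma_l)$ be any frictionless solutions for the bodies $Q_{\delta_l}$ over the floors $h_{\varepsilon^{(l)}}$. Then a subsequence converges, and every limit is a Coulomb solution for $Q$. It satisfies, in $\mathcal D'(0,T)$,*
$$\frac d{dt}\Big(E(\eta)+\tfrac12\|\partial_t\eta\|_H^2\Big)+2R(\eta,\partial_t\eta)+\mu\int_{\partial Q}|\partial_t\eta'|\,d\sigma_n=\langle f,\partial_t\eta\rangle.\tag{2.8}$$

### 2.4. Outlook

We do not treat first-order Kelvin–Voigt viscosity, for which single points cannot carry a force. Friction at self-contact and floors whose scales are not widely separated also remain open. The function $\bar\varepsilon$ comes from a compactness argument and is not explicit.

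## 3. Contact forces, their convergence, and the velocity on the contact set

In this section the domain is either a fixed Lipschitz domain or one of the $Q_\delta$. Rychkov's operator [16] extends functions to $\mathbb R^n$ and is bounded on $W^{s,2}$ for all $|s|\le3$ simultaneously, with bounds depending only on the Lipschitz character. Here $W^{-3,2}$ is the dual of $W^{3,2}_0$. We cut off the extensions outside a fixed ball and use them without change of notation.

### 3.1. Compactness and existence

Define the self-adjoint operator $A\ge1$ on $H$ by
$$\langle Au,\varphi\rangle=\int_Qc_2\nabla^3u:\nabla^3\varphi+u\cdot\varphi\,dx.$$
It acts on each component separately. We norm $V$ by $\|u\|_V^2=\langle Au,u\rangle$. The Gagliardo–Nirenberg inequalities give
$$\|u\|_{C^0}\le C\|u\|_V^\alpha\|u\|_H^{1-\alpha},\qquad\|u\|_{C^1}+\|u\|_{W^{2,2}}\le C|u|_*,\quad\text{where }|u|_*:=\|u\|_V^{5/6}\|u\|_H^{1/6}.\tag{3.1}$$
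Hence, if $E(\eta)\le E_0$, then $\|DE(\eta)\|_{V^*}\le C$ and
$$\big|D_2R(\eta,u)\langle\varphi\rangle-\langle Au,\varphi\rangle\big|\le C\big(|u|_*\|\varphi\|_V+\|u\|_V|\varphi|_*\big).\tag{3.2}$$
In particular $\|u\|_V^2\le C(R(\eta,u)+\|u\|_H^2)$.

We now use (2.2), and test (2.1) both with vertical translations and with functions compactly supported in $Q$. This shows that every motion satisfies
$$\|\eta\|_{W^{1,2}(V)}+\|\partial_t\eta\|_{L^\infty(H)}+\|\partial_{tt}\eta\|_{L^2(W^{-3,2})}+\sigma_n([0,T)\times\partial Q)\le C.\tag{3.3}$$
Testing with $(1-t/r)_+\psi(x)$ and letting $r\to0$ gives $|\int_{\{t=0\}}\psi\cdot d\sigma|\le C\|\psi\|_H$. Since $\partial Q$ is a null set, $\sigma$ does not charge $\{t=0\}$.

**Lemma 3.1.** *Let $(\eta_l,\sigma_l)$ be motions of $Q_l$, where either $Q_l=Q$, or $Q_l=Q_{\delta_l}$ with $\delta_l\to0$. Then a subsequence converges to a motion of $Q$, and $\eta_l\to\eta$ in $C([0,T];C^1(\overline Q))$.*

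*Proof.* By (3.3) and the Aubin–Lions lemma we may assume that $\sigma_l\overset*\rightharpoonup\sigma$, that $\eta_l\rightharpoonup\eta$ in $W^{1,2}(0,T;V)$, and that $\eta_l\to\eta$ in $W^{1,2}(0,T;C^1(\overline Q))$. Put $d_l=\eta_l-\eta$ and $B_l=\nabla\partial_t\eta_l(\nabla\eta_l)^{-1}$. Note that $d_l(0)=0$ on $Q_l$.

Test (2.1) with $d_l$ times cutoffs approximating $1_{[0,t]}$. All terms that do not contain $\nabla^3d_l$ tend to zero. Therefore, uniformly in $t$,
$$\int_0^t\!\!\int_{Q_l}\big[c_0\nabla^3\eta_l+c_2(\nabla^3\partial_t\eta_l-B_l\nabla^3\eta_l)\big]:\nabla^3d_l\to0.$$
The same holds if $\nabla^3\eta_l$ and $\nabla^3\partial_t\eta_l$ are replaced by $\nabla^3\eta$ and $\nabla^3\partial_t\eta$. Indeed, the bracket times $1_{Q_l}$ then converges strongly in $L^2$, while $\nabla^3d_l\rightharpoonup0$. Subtracting, we find
$$\|\nabla^3d_l(t)\|^2_{L^2(Q_l)}\le o(1)+2\int_0^t\|B_l\|_{L^\infty(Q_l)}\|\nabla^3d_l\|^2_{L^2(Q_l)}\,ds.$$
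Gronwall's lemma gives the strong convergence. Each term in (2.1) is now a product of a weakly and a strongly convergent factor, and (2.2) follows by lower semicontinuity. ∎

**Proposition 3.2.** *Frictionless solutions over $h=h_\varepsilon$ exist.*

*Proof.* Let $h_l\le h$ be the mollification of $h$ at scale $1/l$, lowered by $2\mu/l$. Add to $E$ the penalty $P_l(\eta)=\frac l2\int_{\partial Q}(h_l(\eta')-\eta_n)_+^2$, which vanishes at $\eta_0$.

Given $v\in L^2(0,T_0;V)$, put $\eta=\eta_0+\int_0^tv$ and solve the linear problem
$$\partial_tu+D_2R(\eta,u)=f-DE(\eta)-DP_l(\eta),\qquad u(0)=\eta^*,$$
by Lions' theorem. The coefficients are locally Lipschitz in $\eta\in V$, and $\|\eta-\bar\eta\|_{L^\infty(V)}\le T_0^{1/2}\|v-\bar v\|_{L^2(V)}$. So $v\mapsto u$ is a contraction on a ball when $T_0$ is small. The energy identity extends the solution to $[0,T]$. It is a motion with force $-DP_l(\eta_l)$, and $P_l(\eta_l)\le C$.

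Let $(\eta,\sigma)$ be a limit provided by Lemma 3.1. The gap $\eta_n-h(\eta')$ is non-negative on $\partial Q$ and vanishes on the support of $\sigma$. It has no interior minimum, because $\eta(t)$ is a local diffeomorphism, so it is non-negative on $\overline Q$. Finally, near any point $(t,x)$ and for large $l$, the vectors $\nabla h_l(\eta_l')$ lie in the closed convex set $\partial h(\eta'(t,x))$. Differentiation of measures gives $q\in\partial h(\eta')$ $\sigma_n$-a.e. ∎

### 3.2. The velocity on the contact set

On $\mathbb R^{1+n}$ we use the weight and the norms
$$\mathsf w(\omega,\xi)=1+|\omega|+|\xi|^6,\qquad\|u\|_s^2=\int\mathsf w^s|\hat u|^2\,d\omega\,d\xi.$$

**Lemma 3.3.** *Let $s>0$ and let $\lambda\ge0$ be a finite measure. If $|\tilde\lambda|\le\lambda$, then $\|\tilde\lambda\|_{-s}\le C\|\lambda\|_{-s}$. Consequently, for bounded continuous $u$,*
$$\int|u|\,d\lambda\le C\|\lambda\|_{-s}\|u\|_s.\tag{3.4}$$

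*Proof.* The multiplier $\int_0^1r^{s/2}\exp(-r^2\omega^2-r^{1/3}|\xi|^2)\frac{dr}r$ is comparable to $\mathsf w^{-s/2}$. It is the Fourier transform of a superposition $P\ge0$ of Gaussians, and $|P*\tilde\lambda|\le P*\lambda$. This proves the first claim. For the second, choose $\tilde\lambda$ such that $\int|u|\,d\lambda=\int u\cdot d\tilde\lambda$. ∎

Let $\mathcal V=W^{1/2,2}(\mathbb R;H)\cap L^2(\mathbb R;V)$. This is the space of restrictions of functions with $\|u\|_1<\infty$. For measures on $\mathbb R\times\overline Q$, the norm $\|\cdot\|_{-1}$ is therefore equivalent to that of $\mathcal V^*$.

If $u\in\mathcal V$, then $M_ru$ is continuous and converges to $u$ in $\mathcal V$ as $r\to0$. By (3.4), it also converges in $L^1(\lambda)$ whenever $\|\lambda\|_{-1}<\infty$. This defines the trace of $u$, and (3.4) remains valid for it.

By the Fourier transform in time, the operators $\pm\partial_t+A\colon\mathcal V\to\mathcal V^*$ are isomorphisms. Their inverses are given by Duhamel's formula. From (3.1), the spectral theorem and duality we obtain, for $x\in\overline Q$ and $j=0,1$,
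$$\|\partial_t^je^{-tA}\delta_x\|_H+t^{1/2}\|\partial_t^je^{-tA}\delta_x\|_V\le Ct^{-j-\alpha/2}e^{-ct}.\tag{3.5}$$

The next result splits the velocity into the linear response to the contact force and a remainder that is more regular in time.

**Proposition 3.4.** *Let $(\eta,\sigma)$ be a motion, let $\chi\in C_c^\infty((0,T)\times\mathbb R^n;[0,1])$, and put $u=\partial_t(\chi\eta)$. Then $u=z+b$ with $z=(\partial_t+A)^{-1}(\chi\sigma)$, and*
$$\|u\|_{\mathcal V}+\|b\|_{\mathcal V}+\|\chi\sigma_n\|_{-1}\le C,\tag{3.6}$$
$$\int\sup_{0<|r|\le\tau}|M_rb-b|\,\chi\,d\sigma_n\le C\tau^{1/24}\qquad(0<\tau\le1).\tag{3.7}$$
*In particular, $\Delta_r\eta$ converges in $L^1_{loc}(\sigma_n)$ as $r\to0$.*

*Proof. Step 1:* By (3.3), $u$ is bounded in $L^2(W^{3,2})\cap W^{1,2}(W^{-3,2})$, and hence in $\mathcal V$. Testing (2.1) with $\chi\varphi$ gives $\partial_tu+Au=\chi\sigma+\mathcal F$, where
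$$\langle\mathcal F,\varphi\rangle=\langle f-DE(\eta),\chi\varphi\rangle+\langle2\partial_t\chi\,\partial_t\eta+\partial_{tt}\chi\,\eta+A(\partial_t\chi\,\eta),\varphi\rangle+\langle A(\chi\partial_t\eta),\varphi\rangle-D_2R(\eta,\partial_t\eta)\langle\chi\varphi\rangle.$$
By (3.1), the commutator of $A$ and $\chi$ obeys the same bound as (3.2). It follows from (3.3) that
$$|\langle\mathcal F(t),\varphi\rangle|\le f_1(t)\|\varphi\|_V+f_2(t)|\varphi|_*,\qquad\|f_1\|_{L^{12/5}}+\|f_2\|_{L^2}\le C.$$
Since $\mathcal F$ is supported in $(0,T)$, it is bounded in $\mathcal V^*$. This gives (3.6) with $b=(\partial_t+A)^{-1}\mathcal F$.

*Step 2:* Let $|\tilde\lambda|\le\chi\sigma_n$ and $y=(-\partial_t+A)^{-1}\tilde\lambda$. By Lemma 3.3, $\|y\|_{\mathcal V}\le C$. For $|r|\le1$, the difference $y_r=y(\cdot-r)-y$ thus satisfies $\|y_r\|_{L^2(V)}\le C$ and $\|y_r\|_{L^2(H)}\le C|r|^{1/2}$.

Since $\tilde\lambda$ has bounded mass, Duhamel's formula and (3.5) also give
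$$\|y_r\|_{L^1(V)}\le C|r|^{(1-\alpha)/2}\le C|r|^{1/4}.$$
By interpolation, $\|y_r\|_{L^{12/7}(V)}\le C|r|^{1/24}$ and $\|\,|y_r|_*\|_{L^2}\le C|r|^{1/12}$. Therefore
$$\int(b(\cdot+r)-b)\cdot d\tilde\lambda=\int\langle\mathcal F,y_r\rangle\,dt\le C|r|^{1/24}.$$
Taking the supremum over $\tilde\lambda$ gives $\int|b(\cdot+r)-b|\chi\,d\sigma_n\le C|r|^{1/24}$.

The same bound holds for the mollifications of $b$ in time, which are continuous. For these we have
$$\sup_{0<|r|\le\tau}|M_rb-b|\le\int_{-\tau}^\tau|b(\cdot+r)-b|\frac{dr}{|r|},$$
so they satisfy (3.7). Fatou's lemma then gives (3.7) for $b$. ∎

## 4. Friction at a single asperity

In this section we prove Theorem 2.4. Let $(\eta_\varepsilon,\sigma_\varepsilon)$ be frictionless solutions over $h_\varepsilon$. By Lemma 3.1 we may assume that they converge to a motion $(\eta,\sigma)$. Since $h_\varepsilon\to0$ uniformly and $\operatorname{Lip}h_\varepsilon\le\mu+o(1)$, the limit has all the asserted properties except possibly (2.3).

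### 4.1. The equation of the tip

Let $a$ be a tip of $\eta(t_0)$. By (2.7) and the convergence in $C^1$, for small $\varepsilon$ and $(t,x)$ near $(t_0,a)$, the gap $(\eta_\varepsilon)_n-h_\varepsilon(\eta_\varepsilon')$ at $x\ne a$ is strictly larger than at $a$. In this neighbourhood $\sigma_\varepsilon$ is therefore carried by $\{x=a\}$.

Choose $\chi$ supported in the neighbourhood and equal to $1$ near $\overline I\times\{a\}$, where $I\ni t_0$ is an open interval. Suppressing the index $\varepsilon$, we write
$$\chi\sigma_\varepsilon=(-q(t),1)\,\nu\otimes\delta_a,\qquad X(t)=\eta_\varepsilon(t,a),\qquad b(t)=b(t,a).$$
We have $\int\mathsf w^{-1}d\xi=c(1+|\omega|)^{\alpha-1}$. Thus (3.3), (3.6) and the Fourier formula for the Riesz energy yield
$$\nu(\mathbb R)+\iint|t-s|^{-\alpha}\,d\nu(s)\,d\nu(t)\le C.\tag{4.1}$$
In particular $\nu(B)\le C(\operatorname{diam}B)^{\alpha/2}$ for Borel sets $B$.

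Let $G(t)=(e^{-tA}\delta_a)(a)=\|e^{-tA/2}\delta_a\|_{L^2}^2$ for $t>0$, and $G(t)=0$ for $t\le0$. By (3.5),
$$0\le G(t)\le Ct^{-\alpha},\qquad|G'(t)|\le Ct^{-1-\alpha}\qquad(t>0).\tag{4.2}$$
Proposition 3.4 now says that, almost everywhere on $I$,
$$\partial_tX(t)=b(t)+\int G(t-s)(-q(s),1)\,d\nu(s).$$
We define the *velocity at scale $\tau$* by discarding the most recent forces:
$$v_\tau(t)=b(t)+\int_{s<t-\tau}G(t-s)(-q(s),1)\,d\nu(s).\tag{4.3}$$
By (3.4), (3.6) and (4.1),
$$\int\sup_\tau|v_\tau|\,d\nu\le C.\tag{4.4}$$

Let $\Phi_\tau(t)=\min\{\tau^{-\alpha},\tau|t|^{-1-\alpha}\}$ and $\mathcal E(\tau)=\iint\Phi_\tau(t-s)\,d\nu\,d\nu$. Since $\int_0^\infty\Phi_\tau(t)\frac{d\tau}\tau=C|t|^{-\alpha}$, we have
$$\int_0^\infty\mathcal E(\tau)\frac{d\tau}\tau\le C.\tag{4.5}$$
By (4.2), $|M_rG-G1_{(|r|,\infty)}|\le C\Phi_{|r|}$. Together with (3.7) this gives, for $I'\Subset I$ and small $r>0$,
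$$\int_{I'}|\Delta_rX-v_r|\,d\nu\le C\big(r^{1/24}+\mathcal E(r)\big).\tag{4.6}$$
If $\tau''\ge2\tau$ and $\tau\le|r|\le\tau''$, then both $\Phi_{|r|}$ and $G1_{(\tau,|r|]}$ are bounded by $C\int_\tau^{\tau''}\Phi_s\frac{ds}s$. Hence, for small $\tau''$, also
$$\int_{I'}\sup_{\tau\le|r|\le\tau''}|\Delta_rX-v_\tau|\,d\nu\le C(\tau'')^{1/24}+C\int_\tau^{\tau''}\mathcal E(s)\frac{ds}s.\tag{4.7}$$

### 4.2. The tip follows the floor at every scale

We first show that crossing a crease carries little force.

**Lemma 4.1.** *Let $0<\kappa\le\bar c$, $0<\tau\le\tau'<\tau''\le1$ and $12\bar c\tau''<\epsilon$. Let $\xi$ be continuous. Suppose that on a Borel set $S\subset I$ there is a Borel function $|c(t)|\le\bar c$ with*
$$|\Delta_r\xi(t)-c(t)|\le\kappa\qquad\text{for }\tau\le|r|\le\tau''.$$
*Then, outside a subset of $S$ of $\nu$-measure at most $C(\bar c\tau'/\kappa)^{\alpha/2}/\tau''$,*
$$|\Delta_r(Z_\epsilon\circ\xi)(t)-\varsigma c(t)|\le5\kappa\qquad\text{for }\tau\le|r|\le\tau',$$
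*where $\varsigma\in\{\pm1\}$ is any one-sided derivative of $Z_\epsilon$ at $\xi(t)$.*

*Proof.* The conclusion is clear if $|c(t)|\le2\kappa$. It is also clear if $\operatorname{dist}(\xi(t),\frac\epsilon2\mathbb Z)>2\bar c\tau'$, since no crease is crossed. Let $B$ be the set of the remaining times in $S$.

Suppose that $t,s\in B$ and $\tau'\le|t-s|\le\tau''$. Then $\xi(t)$ and $\xi(s)$ are close to the same crease, because $6\bar c\tau''<\epsilon/2$. Hence $\kappa|t-s|\le|\xi(t)-\xi(s)|\le4\bar c\tau'$. So $B$ meets each interval of length $\tau''$ in a set of diameter at most $4\bar c\tau'/\kappa$, and (4.1) applies. ∎

We call $(s_1,\dots,s_L)\in\{\pm1\}^L$ *admissible at time $t$* if each $s_j$ is a one-sided derivative of $Z_{\varepsilon_j}$, taken at $\ell_j\cdot X'(t)$ for $j\le J$ and at $g(X'(t))$ for $j>J$. The slope $p_j$ of the first $j$ layers of the floor is then
$$p_j=\theta m\sum_{i\le j}s_i\ell_i\quad(0\le j\le J),\qquad p_j=\theta k_j\zeta\quad(J\le j\le L),$$
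where
$$\zeta=m\sum_{i\le J}s_i\ell_i,\qquad k_j=1+\sum_{J<i\le j}s_i.$$
For $\nu$-a.e. $t$, the vector $q(t)$ is a convex combination of the $p_L$ that belong to admissible signs. From now on, $\kappa=K^{-3}$.

**Lemma 4.2.** *There are scales $\tau_0>\dots>\tau_L$ with $\tau_0\to0$, and a continuous function $\bar w\colon I\to\mathbb R^{n-1}$ with $\sup_{|t-s|\le\tau_0}|\bar w(t)-\bar w(s)|\to0$, such that the following holds. Write $v_{\tau_j}=(w_j,U_j)\in\mathbb R^{n-1}\times\mathbb R$. For each $I'\Subset I$, outside a subset whose $\nu$-measure tends to zero,*
$$w_0=\bar w+O(\kappa),\qquad U_j=p_j\cdot w_j+O(\kappa)\quad(0\le j\le L)\tag{4.8}$$
*for all admissible signs.*

*Proof. Step 1:* By (2.4), for large $K$ the interval $[\varepsilon_{j+1}^{1/2},\varepsilon_j^2]$ contains $K^4$ non-overlapping intervals of the form $[\tau^{144},\tau]$. Among these, let $[\tau_j,\tau_j'']$ be one on which $\int\mathcal E(s)\frac{ds}s$ is smallest, and put $\tau_j'=(\tau''_j)^{12}$. Then $\tau_j=(\tau_j')^{12}$.

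By (4.5), the sum over $j$ of the selected integrals is at most $CK^{-4}$. By (4.4), (4.7) and Chebyshev's inequality, outside a subset of $I'$ of measure $O(1/K)$ we have, for all $j$,
$$|v_{\tau_j}|\le K,\qquad|\Delta_rX-v_{\tau_j}|\le\kappa\quad\text{for }\tau_j\le|r|\le\tau_j''.\tag{4.9}$$
Put $\bar w=\Delta_{\tau_0''}X'$. By (3.3), $X$ is uniformly $\frac12$-Hölder. So $\bar w$ oscillates by at most $C\tau_0^{1/2}/\tau_0''\to0$ on intervals of length $\tau_0$.

*Step 2:* Let $h^{(j)}$ be the part of (2.5) that contains the scales $\varepsilon_1,\dots,\varepsilon_j$. For each $i\le\min\{j,J\}$, apply Lemma 4.1 to $\xi=\ell_i\cdot X'$ with $\epsilon=\varepsilon_i$ and the scales $(\tau_j,\tau_j',\tau_j'')$.

If $j>J$, summing over $i$ gives
$$\Delta_r(g\circ X')=\zeta\cdot w_j+O(\kappa)\qquad\text{for }\tau_j\le|r|\le\tau_j'.$$
For $J<i\le j$ we can then apply the lemma again, to $\xi=g\circ X'$ with $\epsilon=\varepsilon_i$, the scales $(\tau_j,\tau_j,\tau_j')$, $c=\Delta_{\tau_j}\xi$ and tolerance $C\kappa$.

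Since $12\alpha/2\ge2$, each application removes a set of measure at most $CK\varepsilon_0^2$. There are at most $CK^4$ applications, so the total removed measure tends to zero. On the remaining set,
$$\Delta_{\pm\tau_j}(h^{(j)}\circ X')=p_j\cdot w_j+O(\kappa).$$
Since $|h_\varepsilon-h^{(j)}|\le C\varepsilon_{j+1}\le C\kappa\tau_j$, the same holds with $h_\varepsilon$ in place of $h^{(j)}$.

*Step 3:* The gap $X_n-h_\varepsilon(X')$ is non-negative and vanishes $\nu$-a.e. At such a time its forward difference quotient is non-negative and its backward one is non-positive. By (4.9) and Step 2, both equal $U_j-p_j\cdot w_j+O(\kappa)$. This proves (4.8). ∎

### 4.3. The direction of the force

By (4.3), for $i<j$,
$$(w_j-w_i,\,U_j-U_i)=\int_{\tau_j<t-s\le\tau_i}G(t-s)(-q(s),1)\,d\nu(s).\tag{4.10}$$
Since $G\ge0$, the vertical velocities $U_j$ increase with $j$, and
$$|w_j-w_i|\le(\mu+O(1/K))(U_j-U_i).\tag{4.11}$$

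Let $\mathbf e=\bar w/|\bar w|$ be the sliding direction, chosen arbitrarily where $\bar w=0$. For $\beta>0$ put
$$I_\beta=\{t\in I:\operatorname{dist}(t,\partial I)>\beta,\ \beta<|\bar w(t)|<1/\beta\}.$$
In this subsection, $o(1)$ denotes a function that tends to zero in $\nu$-measure on every $I_\beta$, uniformly over admissible signs. A statement holds *for most $t$* if, in each $I_\beta$, it fails only on a set whose measure tends to zero. Constants may depend on $\beta$.

If $t\in I_\beta$ and $|t-s|\le\tau_0$, then for small $\varepsilon$ we have $s\in I_{\beta/2}$, and $\mathbf e(s)-\mathbf e(t)\to0$ uniformly. The next lemma shows that exceptional times $s$ do not matter in (4.10).

**Lemma 4.3.** *If $\psi$ is uniformly bounded and $\psi=o(1)$, then*
$$\int_{0<t-s\le\tau_0}G(t-s)|\psi(s)|\,d\nu(s)=o(1).$$

*Proof.* We use the one-dimensional maximum principle for Riesz potentials. For $\Gamma>0$, the set $S=\{t:\int|t-s|^{-\alpha}d\nu(s)\le\Gamma\}$ is closed, and $\nu(\mathbb R\setminus S)\le C/\Gamma$ by (4.1). For any $s$, comparison with the nearest points of $S$ on either side shows that $\int_S|t-s|^{-\alpha}d\nu(t)\le2\Gamma$.

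By Fubini's theorem, the integral over $S\cap I_\beta$ of the function in question is at most $C\Gamma\int_{I_{\beta/2}}|\psi|\,d\nu$, which tends to zero. Now let $\Gamma\to\infty$. ∎

**Proposition 4.4.** *We have $q=\mu\mathbf e+o(1)$.*

*Proof. Step 1: Only rising facets are loaded.* For $1\le j\le J$, subtracting two consecutive identities in (4.8) gives
$$\theta m\,s_j\ell_j\cdot w_{j-1}=U_j-U_{j-1}-p_j\cdot(w_j-w_{j-1})+O(\kappa).$$
Here $|p_j|\le\theta+O(1/K)$. From (4.11) and $\theta\mu<1$ we obtain, for most $t$,
$$c(U_j-U_{j-1})-C\kappa\le\theta m\,s_j\ell_j\cdot w_{j-1}\le2(U_j-U_{j-1})+C\kappa.\tag{4.12}$$
We claim that
$$\zeta=\mathbf e+o(1),\qquad U_J\ge c>0\ \text{ for most }t.\tag{4.13}$$
If $n=2$, the first inequality in (4.12) gives $\zeta=s_1=\mathbf e$. The second, together with $U_0=O(\kappa)$, gives $U_1\ge c$.

*Step 2: Proof of (4.13) for $n=3$.* Write $w^\circ=w/|w|$. By (4.11) and (4.12),
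$$|w_j-w_{j-1}|\le CK^{-2}(|w_{j-1}|+1/K).$$
There are $K^2$ steps. Hence $c\le|w_j|\le C$ and $w_j-w_{j-1}=O(K^{-2})$ for all $j\le J$.

The first inequality in (4.12) also gives $s_j\ell_j\cdot w_{j-1}\ge-C/K$. Since $s_j=\pm1$, this means
$$s_j\ell_j\cdot w_{j-1}\ge|\ell_j\cdot w_{j-1}|-C/K.$$
Consider the blocks $\zeta^{(i)}=\frac\pi{2K}\sum_{j=iK+1}^{iK+K}s_j\ell_j$. Within a block, $w_{j-1}=w_{iK}+O(1/K)$. So (2.6) yields $|\zeta^{(i)}|\le1+C/K$ and $\zeta^{(i)}\cdot w_{iK}^\circ\ge1-C/K$. Therefore
$$\zeta=\frac1K\sum_{i=0}^{K-1}\zeta^{(i)}=\frac1K\sum_{i=0}^{K-1}w_{iK}^\circ+O(K^{-1/2}).\tag{4.14}$$

It remains to show that the $w_j$ do not turn. Let $\mathbf e^\perp$ be $\mathbf e$ rotated by a right angle, and suppose that
$$|\mathbf e^\perp\cdot\zeta|\le\varrho+o(1)\tag{4.15}$$
for some constant $\varrho$. This is true for $\varrho=1$. Since $\theta|k_L|\le\mu$, it implies $|\mathbf e^\perp\cdot q|\le\mu\varrho+o(1)$. By (4.10), Lemma 4.3 and (4.8), uniformly in $j\le J$,
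$$|\mathbf e^\perp\cdot w_j|\le\mu\varrho\,(U_j-U_0)+o(1)\le\mu\theta\varrho\,|w_j|+o(1).$$
By (4.14), estimate (4.15) then holds with $\mu\theta\varrho$ in place of $\varrho$. Since $\mu\theta<1$, iteration shows that it holds for every $\varrho>0$. Hence $\max_{j\le J}|\mathbf e^\perp\cdot w_j^\circ|=o(1)$.

Now $w_0^\circ=\mathbf e+o(1)$, and consecutive directions differ by $O(K^{-2})$, so they cannot jump to $-\mathbf e$. Thus $w_j^\circ=\mathbf e+o(1)$ uniformly in $j\le J$. By (4.14) we get $\zeta=\mathbf e+o(1)$, and by (4.8) we get $U_J=\theta|w_J|+o(1)$. This proves (4.13).

*Step 3: The terraces.* Let $J\le j\le L$. The number of such indices is the fixed integer $N$. By (4.4), (4.8) and (4.13),
$$U_j=\theta k_j\,\mathbf e\cdot w_j+o(1),\qquad U_j\ge U_J\ge c\ \text{ for most }t.\tag{4.16}$$
So for most $t$ no $k_j$ vanishes. As $k_J=1$ and the steps are $\pm1$, all $k_j$ are at least $1$. Consequently $\mathbf e\cdot w_j\ge c'>0$ and $\mathbf e\cdot q\ge0$ for most $t$.

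By (4.10) and Lemma 4.3, it follows that $\mathbf e\cdot w_j\le\mathbf e\cdot w_{j-1}+o(1)$ for $j>J$. Inserting this and $U_j\ge U_{j-1}$ into (4.16), we find
$$(k_j-k_{j-1})\,\mathbf e\cdot w_{j-1}\ge-o(1).$$
Hence $k_j=k_{j-1}+1$ for most $t$. Thus $k_L=N$, and $p_L=\mu\mathbf e+o(1)$ for all admissible signs. The same holds for their convex combination $q$. ∎

### 4.4. Proof of Theorem 2.4

Existence is Proposition 3.2, and only (2.3) remains to be shown. In this proof, $o(1)$ refers to convergence in $\nu$-measure on compact subsets of $I$.

Where $|\bar w|\le\beta$ we have $|\mu|\bar w|-q\cdot\bar w|\le3\mu\beta$. By (4.4) and (4.8), the times with $|\bar w|\ge1/\beta$ have measure at most $C\beta$ in the limit. Proposition 4.4 therefore gives
$$\mu|\bar w|-q\cdot\bar w=o(1).$$

Fix a small $r>0$ and put $\Theta=|\Delta_rX-v_r|$. For small $\varepsilon$ we have $\tau_0<r$. As in (4.11),
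$$|w_0-v_r'|\le2\mu\big(U_0-(v_r)_n\big).$$
Here $U_0=o(1)$ by (4.8). Moreover $\Delta_rX_n\ge-C\varepsilon/r$ at contact times, so $-(v_r)_n\le\Theta+o(1)$. It follows that $|\bar w-\Delta_rX'|\le C\Theta+o(1)$, and hence
$$\mu|\Delta_rX'|-q\cdot\Delta_rX'\le C\Theta+o(1).$$
The left-hand side is bounded uniformly in $\varepsilon$. Multiply by $\phi\in C_c(I;[0,1])$, integrate against $\nu$, and use (4.6).

As $\varepsilon\to0$, the quotient $\Delta_rX$ converges uniformly and $\nu\overset*\rightharpoonup\nu_0$, where $\chi\sigma_n=\nu_0\otimes\delta_a$. With $q$ now denoting the density of the limit force, we obtain
$$\int\phi\,\big(\mu|\Delta_r\eta'|-q\cdot\Delta_r\eta'\big)\chi\,d\sigma_n\le Cr^{1/24}+C\iint\Phi_r(t-s)\,d\nu_0\,d\nu_0.$$
The measure $\nu_0$ satisfies (4.1) by lower semicontinuity. Also $\Phi_r(t)\le|t|^{-\alpha}$, and $\Phi_r(t)\to0$ as $r\to0$ for $t\neq0$. So the right-hand side tends to zero with $r$. By Proposition 3.4,
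$$\int\phi\,\big(\mu|\partial_t\eta'|-q\cdot\partial_t\eta'\big)\chi\,d\sigma_n\le0.$$
The integrand is non-negative because $|q|\le\mu$. This proves (2.3). ∎

## 5. Proof of the main theorem

We need two more facts: only asperities touch the floor, and Coulomb's law survives as the asperities become dense.

**Lemma 5.1.** *Assume (H). If $\Lambda\ge\Lambda_0(\mu,\gamma)$ and $\delta$ is small, then for every deformation $\eta$ of $Q_\delta$ with energy at most $E_0$, every minimum point of $\eta_n$ belongs to $S_\delta$ and is a tip.*

*Proof.* Suppose that this fails for deformations $\eta^\delta$ and minimum points $x_\delta$, with $\delta\to0$. After translations and passing to a subsequence, $\eta^\delta\to\eta$ in $C^1$ and $x_\delta\to x_0$. The limit has $E(\eta)\le E_0$ on $Q$, and $x_0$ minimizes $\eta_n$ on $\overline Q$.

The matrix $F=\nabla\eta(x_0)$ is invertible. Hence $x_0\in\partial Q$, and $\nabla\eta_n(x_0)$ is a positive multiple of $\mathbf n=n_Q(x_0)$. It follows that $(F\mathbf n)_n=|\nabla\eta_n(x_0)|\ge|F|/\gamma$, and so
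$$(F\mathbf n)_n-\mu|(F\mathbf n)'|\ge2c_*|F|,\qquad2c_*:=\big(1-\mu\sqrt{\gamma^2-1}\big)/\gamma>0.$$

Let $x=p+sn_Q(p)\in\overline{Q_\delta}$ be near $x_0$, and let $a\in S_\delta$ be nearest to $p$. Then $|p-a|\le s/\Lambda$, so
$$x-a=s\big(\mathbf n+O(1/\Lambda)+o(1)\big)$$
as $x\to x_0$ and $\delta\to0$. For $\Lambda\ge\Lambda_0(\mu,\gamma)$ we obtain
$$\eta^\delta_n(x)-\eta^\delta_n(a)\ge\mu|(\eta^\delta)'(x)-(\eta^\delta)'(a)|+c_*|F||x-a|.$$
Taking $x=x_\delta$ shows that $x_\delta\in S_\delta$. Taking $x$ close to $x_\delta$ then gives (2.7), a contradiction. ∎

The next estimate comes from taking difference quotients in the complementarity condition. This idea is familiar from the translation method [7]. For linear Kelvin–Voigt contact, Fourier analysis in time was used in [14].

**Proposition 5.2.** *There is $\vartheta>0$ with the following property. Let $(\eta,\sigma)$ be a motion of $Q_\delta$ with $\eta_n\ge0$, and with $\eta_n=0$ $\sigma_n$-a.e. For $\chi$ and $u$ as in Proposition 3.4,*
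$$\int|M_ru-u|\,\chi\,d\sigma_n\le Cr^{\vartheta/8}\qquad(0<r\le1),$$
*where $C$ and $\vartheta$ are independent of $\delta$.*

*Proof. Step 1:* Put $\lambda=\chi\sigma_n$. On its support, $M_ru_n=\Delta_r(\chi\eta_n)$ is non-negative for $r>0$ and non-positive for $r<0$. Hence $u_n=0$ $\lambda$-a.e. By (3.6) and (3.7), for all $r>0$,
$$\int(z_n-M_rz_n)\,d\lambda\le\int|b-M_rb|\,d\lambda\le C\min\{r,1\}^{1/24}.\tag{5.1}$$

Let $\hat z$ be the Fourier transform of $z_n$ in time, so that $\hat\lambda=(i\omega+A)\hat z$. Since $\lambda$ is supported on the boundary, $|\omega|\|\hat z\|_{W^{-3,2}}\le C\|\hat z\|_V$. By interpolation,
$$|\omega|\,\|\hat z\|_H^2\le C_0\|\hat z\|_V^2.\tag{5.2}$$
The symbol of $M_r$ is $\frac{\sin s}s+i\frac{1-\cos s}s$ with $s=r\omega$. Plancherel's theorem, (5.1) and (5.2) give
$$\int\psi(r|\omega|)\,\|\hat z\|_V^2\,d\omega\le C\min\{r,1\}^{1/24},\qquad\psi(s)=1-\frac{\sin s}s-C_0\frac{1-\cos s}s.\tag{5.3}$$

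*Step 2:* The function $\psi$ is bounded and satisfies $\psi(s)\ge-C_0s$. There is $s_0$ such that $\psi\ge\frac12$ on $[s_0,\infty)$. For $s_1\le s_0$ we therefore have
$$\int_{s_1}^\infty\psi(s)s^{-1-\vartheta}\,ds\ge\frac{s_0^{-\vartheta}}{2\vartheta}-\frac{C_0s_0^{1-\vartheta}}{1-\vartheta}\ge1,$$
provided $\vartheta<1/24$ is small enough. For $s_1>s_0$ the integral is positive.

Multiply (5.3) by $r^{-1-\vartheta}$, integrate over $(r_0,\infty)$, and let $r_0\to0$. This yields $\int|\omega|^\vartheta\|\hat z\|_V^2\,d\omega\le C$. In view of (5.2), $|\partial_t|^{\vartheta/2}\lambda$ is bounded in $\mathcal V^*$. In terms of the Fourier transform in space and time,
$$\int|\omega|^\vartheta\mathsf w^{-1}|\hat\lambda|^2\,d\omega\,d\xi\le C.$$

*Step 3:* Where $|\omega|\ge\mathsf w^{1/4}$ we have $\mathsf w^{\vartheta/4}\le|\omega|^\vartheta$. On the complementary region we use $|\hat\lambda|\le C$. The part of that region with $\mathsf w\le\Gamma$ has measure at most $C\Gamma^{1/4+\alpha}\le C\Gamma^{3/4}$, so $\mathsf w^{-1+\vartheta/4}$ is integrable over it. Therefore $\|\lambda\|_{-1+\vartheta/4}\le C$. By (3.4),
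$$\int|M_ru-u|\,d\lambda\le C\|M_ru-u\|_{1-\vartheta/4}\le Cr^{\vartheta/8}\|u\|_1.\qquad∎$$

**Proof of Theorem 2.5.** *Step 1: The floor becomes flat.* Fix a small $\delta$. By Theorem 2.4 and Lemma 5.1, every limit as $\varepsilon\to0$ of frictionless solutions for $Q_\delta$ is a Coulomb solution for $Q_\delta$.

Measure the distance between motions by the supremum norm of the deformations, plus a fixed metric for the weak* topology on the measures that satisfy (3.3). By Lemma 3.1 and contradiction, there is $\bar\varepsilon(\delta)>0$ such that every frictionless solution with $\varepsilon\le\bar\varepsilon(\delta)$ lies within distance $\delta$ of a Coulomb solution for $Q_\delta$.

The sequence in the theorem has convergent subsequences by Lemma 3.1. By what we have just shown, each of its limits $(\eta,\sigma)$ is also a limit of Coulomb solutions $(\eta^\delta,\sigma^\delta)$ for $Q_\delta$.

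*Step 2: The body becomes smooth.* The conditions $\eta_n\ge0$, $\eta_n\sigma_n=0$ and $|\sigma'|\le\mu\sigma_n$ pass to the limit. Let $\phi\in C_c((0,T);[0,1])$ and choose $\chi=1$ near $\operatorname{supp}\phi\times\overline Q$. By (2.3) and Proposition 5.2, for small $r>0$,
$$\int\phi\,\Big(\mu|\Delta_r(\eta^\delta)'|\,d\sigma^\delta_n+\Delta_r(\eta^\delta)'\cdot d(\sigma^\delta)'\Big)\le2\mu\int\phi\,|\Delta_r\eta^\delta-\partial_t\eta^\delta|\,d\sigma_n^\delta\le Cr^{\vartheta/8}.$$
For fixed $r$, the quotients $\Delta_r\eta^\delta$ converge uniformly. Letting first $\delta\to0$ and then $r\to0$, we obtain
$$\int\phi\,\big(\mu|\partial_t\eta'|-q\cdot\partial_t\eta'\big)\,d\sigma_n\le0.$$
This is (2.3), so $(\eta,\sigma)$ is a Coulomb solution.

*Step 3: Energy balance.* Let $\mathcal M$ be a symmetric mollification in time and $\phi\in C_c^\infty(0,T)$. Test (2.1) with $\mathcal M(\phi\mathcal M\partial_t\eta)$. The inertial term equals $-\frac12\int\phi'\|\mathcal M\partial_t\eta\|_H^2\,dt$.

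As the mollification is removed, the test function converges to $\phi\,\partial_t\eta$ in $\mathcal V$, and hence in $L^1(\sigma_n)$. As in Step 1 of Proposition 5.2, $\partial_t\eta_n=0$ $\sigma_n$-a.e. By (2.3), the force term therefore tends to $-\mu\int\phi|\partial_t\eta'|\,d\sigma_n$. The chain rule for $E$ gives (2.8). ∎

## 6. Physical considerations

### 6.1. The hypothesis on shear

The frame-indifferent density
$$W(F)=|F^TF-I|^2+\big((\det F)^{-n}-1\big)^2\qquad(\det F>0)$$
satisfies (W.1)–(W.3) and vanishes only on rotations. Hypothesis (H) holds in each of the following situations.

1. *Arbitrary data and small $\mu$.* The number $\gamma$ is finite and does not depend on $\mu$.
2. *Arbitrary $\mu$ and a stiff body.* Take the density above, let $\eta_0$ be a rigid placement, and multiply $E$ by a large constant. Then $E_0$ does not change, while $\gamma\to1$ by compactness. The deformations are $C^1$-close to rigid motions, so they are injective and self-contact does not occur.
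3. *Arbitrary $\mu$ and arbitrary data, for a material with limited distortion.* This is the case $\mathcal O\subset\{|F||F^{-1}|<\gamma_0\}$ with $\mu^2(\gamma_0^2-1)<1$.

The hypothesis enters only through Lemma 5.1. Theorem 2.4 does not require it.

### 6.2. Euler's model and Leslie's objection

For $n=2$ and $N=1$, Proposition 4.4 says that during sliding asymptotically all the load is carried by the rising sides of the teeth. This is what Euler assumed. The cancellation predicted by Leslie does not occur, because the descending sides carry no load in the limit.

The microscopic problem has no dissipative mechanism other than $R$, yet (2.8) contains the additional term $\mu|\partial_t\eta'|\sigma_n$. Viscosity is needed to produce this term, but the friction coefficient does not depend on it: the proof uses $G$ only through (4.2). The constants $c_1,c_2>0$ may be arbitrarily small, and the floor (2.5) is the same for all materials and data.
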